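\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problemA}{Problem A}
\newtheorem*{problemB}{Problem B}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\one{\mathbf{1}}
\newcommand\wh{\widehat}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Paraboloids and spheres are $\Lambda(p)$ sets]{Paraboloids and spheres are $\Lambda(p)$ sets\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
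We prove that, for every $d$ and $p=2+\frac1{2d}$,
$$\Big\|\sum_{n\in\Z^d}c_ne^{2\pi i(n\cdot x+|n|^2t)}\Big\|_{L^p(\T^{d+1})}\le C_d\norm{c}_{\ell^2},$$
with no factor depending on the size of the frequencies. The same holds in the mean for arbitrary real frequencies. This establishes Bourgain's periodic Strichartz conjecture for a range of exponents above $2$.

It follows that the $L^1$, $L^2$ and $L^p$ norms of an eigenfunction on a flat torus are comparable, uniformly in the eigenvalue. This extends the theorem of Cooke and Zygmund, with a smaller exponent, to all dimensions. We also obtain Fourier inequalities with non-monotone radial weights, and the observability of the free Schr\"odinger equation on $\T^d$ from every space-time set of positive measure.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Write $e(t)=e^{2\pi it}$ and let $\wh f(n)=\int_{\T^d}f(x)e(-n\cdot x)\,dx$. It is a classical problem to find the weights $u$ on $\Z^d$ for which
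\begin{equation}\label{eq:weighted}
\|u\wh f\,\|_{\ell^2}\lesssim\norm{f}_{L^{p'}(\T^d)},\qquad p>2.
\end{equation}
For monotone weights, such estimates go back to Hardy, Littlewood and Pitt. They follow by interpolation from the $L^1\to\ell^\infty$ bound and Parseval's identity. Saucedo and Tikhonov \cite{ST} showed that this method is exhaustive: a Fourier inequality with radially monotone weights, or between rearrangement-invariant spaces, is true only if it is true for every operator of joint strong type $(1,\infty;2,2)$. They also pointed out, by means of a lacunary example, that this principle fails without monotonicity.

The simplest radial weight that is not monotone is the indicator of a sphere, and every radial weight is a superposition of these. In the plane, Cooke \cite{Cooke} and Zygmund \cite{Zyg} discovered that
\begin{equation}\label{eq:zyg}
\sup_{r>0}\Big(\sum_{|n|=r}|\wh f(n)|^2\Big)^{\frac12}\lesssim\norm{f}_{L^{4/3}(\T^2)}.
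\end{equation}
No rearrangement argument can give \eqref{eq:zyg}, because the number of lattice points on a circle is unbounded. The inequality holds because a non-zero vector is a chord of a circle in at most two ways. The same argument applies to the parabola. In higher dimensions a chord has unboundedly many representations, and the argument breaks down.

\subsection{Statement of the problem}
A set of frequencies is a $\Lambda(p)$ set, $p>2$, if $\norm{f}_p\lesssim\norm{f}_2$ for all trigonometric polynomials with spectrum in it. By duality, this is \eqref{eq:weighted} for the indicator of the set. Spheres are horizontal sections of the paraboloid, so the basic question is the following.

\begin{problemA}
Let $d\ge2$. Is $\{(n,|n|^2):n\in\Z^d\}$ a $\Lambda(p)$ set for some $p>2$?
\end{problemA}

Let us describe the background of this problem.

\noindent 1. Bourgain \cite{B1} conjectured in 1993 that the answer is positive for all $p<2+\frac4d$. The corresponding question for spheres is discussed in \cite{B2}.

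\noindent 2. For frequencies $|n|\le N$, the decoupling theorem of Bourgain and Demeter \cite{BD} gives the inequality for $p\le2+\frac4d$ with the constant $C_\varepsilon N^\varepsilon$. For $d=2$ and $p=4$, Herr and Kwak \cite{HK} found the sharp constant $(\log N)^{1/4}$. Interpolating these bounds with $p=2$ makes the loss smaller but leaves it unbounded.

\noindent 3. Above the critical exponent, where the constant is a power of $N$, the additional factor $N^\varepsilon$ can be removed \cite{B1,KV}. Those arguments do not apply below the critical exponent. To the best of our knowledge, a bounded constant was not known for any $p>2$, either for the paraboloid with $d\ge2$ or for spheres in $\Z^d$ with $d\ge3$.

\noindent 4. Burq and Zhu \cite{BZhu} reduced the observability of Schr\"odinger equations on tori from measurable sets to an integrability estimate that is weaker than Bourgain's conjecture.

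\subsection{Notation}
For a function $F$ on a non-atomic probability space, $F^*$ is the non-increasing rearrangement of $|F|$ on $(0,1)$, and
$$F^{**}(t)=\frac1t\int_0^tF^*=\frac1t\sup_{|S|=t}\int_S|F|.$$
The map $F\mapsto F^{**}(t)$ is subadditive. The average of $F$ over a set $S$ is $\langle F\rangle_S$, the orthogonal projection onto a subspace $E$ is $P_E$, and $p'$ is the exponent conjugate to $p$. The constants in $\lesssim$ depend only on the dimension and on exponents that have been fixed. They never depend on the frequencies.

\subsection{Main result}
The following theorem solves Problem A. It requires neither integrality nor separation of the frequencies.

\begin{theorem}\label{th:main}
Let $d\ge1$ and $p=2+\frac1{2d}$. There is a constant $C_d$ such that, for every finite set $\Xi\subset\R^d$ and all complex numbers $c_\xi$,
$$\lim_{R\to\infty}\frac1{(2R)^{d+1}}\int_{[-R,R]^{d+1}}\Big|\sum_{\xi\in\Xi}c_\xi e(\xi\cdot x+|\xi|^2t)\Big|^pdx\,dt\le C_d^p\Big(\sum_{\xi\in\Xi}|c_\xi|^2\Big)^{\frac p2}.$$
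In particular, $\{(n,|n|^2):n\in\Z^d\}$ is a $\Lambda(p)$ set.
\end{theorem}

\begin{remark}
The order $1/d$ of $p-2$ is optimal. Indeed, for $\Xi=\{1,\dots,N\}^d$ and $c_\xi=1$, the sum has modulus $\gtrsim N^d$ on a subset of $\T^{d+1}$ of measure $\gtrsim N^{-d-2}$, which excludes $p>2+\frac4d$. We do not obtain the whole range conjectured by Bourgain.
\end{remark}

\subsection{Applications}
The first application answers the question left open by \eqref{eq:zyg}.

\begin{problemB}
Let $d\ge3$. Are the $L^2$-normalized eigenfunctions of the Laplacian on $\T^d$ uniformly bounded in $L^p$ for some $p>2$?
\end{problemB}

Corollary \ref{co:eigen} shows that they are, on every flat torus. Corollary \ref{co:radial} gives \eqref{eq:weighted} for radial weights under a condition in which each sphere is counted once, however many lattice points it contains. Corollary \ref{co:obs} gives observability from measurable sets.

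\subsection{Structure of the article}
Section \ref{sec:aux} contains standard tools. In Section \ref{sec:LW} we prove a Loomis--Whitney inequality for non-negative functions whose spectra lie in cones of fixed aperture. Its constant does not depend on the number of scales involved.

Theorem \ref{th:main} is proved in Section \ref{sec:main}. We test the square of the exponential sum against non-negative weights that are nearly constant, at every scale, along a $k$-dimensional subspace $E$. The case $k=d$ is trivial, and the case $k=0$ is the theorem. Such a weight sees only the chords of the frequency set that are nearly orthogonal to $E$. The two ends of such a chord supply one more direction of near constancy. Together with Section \ref{sec:LW}, this allows a descending induction on $k$. The applications are derived in Section \ref{sec:appl}.

Several ingredients have well-known predecessors. Section \ref{sec:LW} is related to the multilinear estimates of Bennett, Carbery and Tao \cite{BCT,Tao} and to compensated integrability \cite{DR,Serre}. Iterating the Loomis--Whitney inequality in long steps is an idea of Guth \cite{Guth}; here the steps are measured by the growth of the functions and not by scale. Passing from a spectral condition to an approximate martingale inequality is in the spirit of M\"uller \cite{Mul}. In Section \ref{sec:main} we use the Whitney decomposition of \cite{TVV}, and an orthogonality argument of the kind found in the high-low method \cite{GMW}.

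\section{Auxiliary results}\label{sec:aux}
\subsection{Means and transference}
Let $\Lambda\ne\{0\}$ be a finitely generated subgroup of $\R^n$, not necessarily discrete. Its dual group $X$ is a torus, which we equip with the Haar probability measure. The characters of $X$ are denoted by $e_\zeta$, $\zeta\in\Lambda$. Thus the spectrum $\spec F$ of a function on $X$ is a subset of $\R^n$, and a function $m$ on $\R^n$ defines a multiplier $m(D)$.

The group $\R^n$ acts on $X$ by the rule $e_\zeta(x+z)=e_\zeta(x)e(\zeta\cdot z)$. Convolutions with kernels on $\R^n$, or on its subspaces, refer to this action. If $F$ is continuous, then the mean value of $z\mapsto F(x+z)$ over $\R^n$ equals $\int_XF$. Fej\'er means on $X$ preserve non-negativity and do not increase the spectrum, the $L^s$ norms or $F^{**}$.

When $n=d+1$ we write $\zeta=(\eta,\tau)\in\R^d\times\R$. For $y>0$ we let $W_y$ be the image of $W$ under the multiplier $e^{-2\pi y|\eta|}$, that is, its Poisson integral in the first $d$ variables. We put
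$$W_y'=y\,\partial_yW_y,\qquad g(W)=\Big(\int_0^\infty|W_y'|^2\frac{dy}y\Big)^{\frac12}.$$
The next lemma consists of classical Euclidean estimates \cite{Stein}, transferred to $X$ as in \cite{Cal,CW}.

\begin{lemma}\label{le:transfer}
Let $1<s<\infty$. The following hold uniformly in $\Lambda$.
\begin{enumerate}[label=(\roman*)]
\item If $MF(x)$ is the supremum of the averages of $|F(x+z)|$ over the balls centred at $0$ in a fixed subspace of $\R^n$, then $(MF)^*\lesssim F^{**}$.
\item The indicator of a half-space $\{\zeta\cdot v>0\}$ is a multiplier on $L^s(X)$, uniformly in $v$.
\item If $m(\eta)$ is smooth and homogeneous of degree $0$ for $\eta\neq0$, and $m(0)=0$, then $m(D)$ is bounded on $L^s(X)$.
\item $\norm{g(W)}_s\lesssim\norm{W}_s$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{le:small}
Let $W\ge0$ be a trigonometric polynomial, $1<r<2$ and $\delta>0$. Then
$$g_\delta(W):=\Big(\int_0^\infty|W_y'|^2\one_{\{W_y\le\delta\}}\frac{dy}y\Big)^{\frac12}\quad\text{satisfies}\quad\norm{g_\delta(W)}_2^2\lesssim\delta^{2-r}\int_XW^r.$$
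\end{lemma}
\begin{proof}
This is the Hardy--Stein argument. For $\varepsilon>0$ put $I(y)=\int_X(W_y+\varepsilon)^r$. Harmonicity and integration by parts give
$$I''(y)\ge r(r-1)\int_X(W_y+\varepsilon)^{r-2}|\partial_yW_y|^2.$$
Since $I$ is non-negative, non-increasing and convex, $\int_0^\infty yI''(y)\,dy\le I(0)$. Restrict the integration to $\{W_y\le\delta\}$ and let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{le:pairing}
Let $1<q<2$, $s=2q'$, $\alpha>0$ and $0\le w\le1$. If $\norm{V}_2\lesssim w\alpha^{1/2}$, $\norm{V}_s\lesssim\alpha^{1/s}$ and $F^*(t)\le\lambda(\alpha/t)^{1/q}$, then
$$\int_X|VF|\lesssim w^{1/s}\lambda\alpha.$$
\end{lemma}
\begin{proof}
We may assume that $w>0$. We have $V^*(\alpha t)\lesssim\min(wt^{-1/2},t^{-1/s})$. By the Hardy--Littlewood rearrangement inequality,
$$\frac1{\lambda\alpha}\int_X|VF|\lesssim\int_0^wt^{-\frac1s-\frac1q}dt+w\int_w^\infty t^{-\frac12-\frac1q}dt\lesssim w^{1/s}.$$
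\end{proof}

\subsection{A square function}
For a Schwartz function $K$ on $\R^n$ put $K_l(z)=2^{ln}K(2^lz)$ and
\begin{gather*}
S_Kg(z)=\Big(\sum_{l\in\Z}\sup_{|v|_\infty\le4\cdot2^{-l}}|K_l*g(z+v)|^2\Big)^{\frac12},\\
\norm{K}_*=\sum_{|\beta|\le n+1}\int|\partial^\beta K(z)|(1+|z|)^{\frac12}dz.
\end{gather*}

\begin{lemma}\label{le:square}
If $\int K=0$, then $|\{S_Kg>\sigma\}|\lesssim\sigma^{-1}\norm{K}_*\norm{g}_1$.
\end{lemma}
\begin{proof}
Let $\norm{K}_*=1$. By the Sobolev inequality, the supremum in $S_Kg(z)$ is at most a constant times
$$\sum_{|\beta|\le n}\big\langle|(\partial^\beta K)_l*g|\big\rangle_{z+2^{-l}[-4,4]^n}.$$
For these $\beta$ we have $|\wh{\partial^\beta K}(\zeta)|\lesssim\min(|\zeta|^{1/2},|\zeta|^{-1})$, so $S_K$ is bounded on $L^2$. Suppose that $g$ has integral zero and is supported in a cube $Q$ of side $\ell$. Then the integral of the displayed expression outside $20Q$ is $\lesssim\min(2^l\ell,(2^l\ell)^{-1/2})\norm{g}_1$, which is summable in $l$. The Calder\'on--Zygmund decomposition now gives the result.
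\end{proof}

\subsection{The Loomis--Whitney inequality}
Write $\R^n=V_1\oplus V_2\oplus V_3\oplus V_4$, where the $V_j$ are coordinate subspaces, some of which may be $\{0\}$. Accordingly, write $\zeta=(\zeta_1,\dots,\zeta_4)$.

\begin{lemma}[\cite{LW,Finner}]\label{le:LW}
Suppose that $B_j\ge0$ does not depend on the variables of $V_j$. Then, for every cube $Q$ with sides parallel to the axes,
$$\Big\langle\prod_{j=1}^4B_j^{1/3}\Big\rangle_Q\le\prod_{j=1}^4\langle B_j\rangle_Q^{1/3}.$$
\end{lemma}

\section{A Loomis--Whitney inequality for conical spectra}\label{sec:LW}
In this section we replace the exact invariance in Lemma \ref{le:LW} by a spectral condition. One of the four functions is allowed to contain an error $G$, and only this error, not the function itself, appears in the upper bound.

\begin{theorem}\label{th:cone}
Let $0<a<\frac13$. There is $\kappa=\kappa(n,a)\in(0,1)$ with the following property. Let $F_1,\dots,F_4\ge0$, $G$ and $H$ be bounded functions on $X$, with $F_4=G+H$ and $\int_XH=0$. Assume that
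$$\spec F_j\subset\{|\zeta_j|\le\kappa|\zeta|\}\quad(j=1,2,3),\qquad\spec H\subset\{|\zeta_4|\le\kappa|\zeta|\}.$$
Then
$$\int_X(F_1F_2F_3F_4)^a\lesssim\int_0^1\big(F_1^{**}F_2^{**}F_3^{**}G^{**}\big)^a\,dt.$$
\end{theorem}

We first prove a local estimate that covers all scales but only a bounded range of heights. We then iterate it.

\subsection{The local estimate}
Let $I=[-\frac12,\frac12]^n$ and $\Psi(s_1,\dots,s_4)=\prod_j(1+s_j)^{1/3}$.

\begin{lemma}\label{le:local}
Let $0<b<1$, $R\ge1$, and let $\kappa=4^{-m}$ be sufficiently small in terms of $R$. For $j=1,\dots,4$, suppose that $g_j\ge0$ and $\widetilde g_j$ are functions on $\R^n$ such that
$$\norm{g_j}_1\le1,\qquad\norm{g_j-\widetilde g_j}_1\le\kappa^n,$$
and the Fourier transform of $\widetilde g_j$ is supported in $\{|\zeta_j|\le1+\kappa|\zeta|\}$. Put
$$\mathcal M(z)=\sup_{r>0}\Psi\big(\langle g_1\rangle_{z+[-r,r]^n},\dots,\langle g_4\rangle_{z+[-r,r]^n}\big).$$
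Then $|\{z\in I:\mathcal M(z)>\sigma\}|\lesssim\sigma^{-b}$ for $0<\sigma\le R$, with a constant independent of $R$.
\end{lemma}

\begin{proof}
Let $U_0,U_1,\dots$ be independent and uniformly distributed on $I$. Let $\Phi$ be the density of $\sum_{l\ge0}2^{-l}U_l$. It is smooth, even, supported in $[-1,1]^n$, and $\Phi\ge2^{-n}$ on $I$. The functions $g_j^l=g_j*\Phi_l$ satisfy
\begin{equation}\label{eq:mart}
g_j^l(z)=\E\,g_j^{l+1}(z+2^{-l}U_l).
\end{equation}
Let $\chi$ be a smooth function on $\R$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

\textbf{Step 1. Large scales.} Let $h_j$ be the image of $\widetilde g_j*\Phi_m$ under the multiplier $\chi(\kappa|\zeta|)$. Then $\norm{h_j}_1\lesssim1$, $\wh h_j$ is supported in $\{|\zeta_j|\le3\}$, and
$$\|g_j^m-h_j\|_\infty\lesssim\kappa^n\norm{\Phi_m}_\infty+\int_{|\zeta|\ge1/\kappa}|\wh\Phi(\sqrt\kappa\,\zeta)|\,d\zeta\lesssim1.$$
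Bernstein's inequality in the variables of $V_j$ therefore gives
\begin{equation}\label{eq:top}
g_j^m\lesssim1+B_j,\qquad B_j(z):=\int_{V_j}|h_j(z+v)|\,dv,\qquad\int_{V_j^\perp}B_j\lesssim1.
\end{equation}
For $r\ge2^{-m-2}$ it follows that
$$\langle g_j\rangle_{z+[-r,r]^n}\lesssim\langle g_j^m\rangle_{z+[-5r,5r]^n}\lesssim1+MB_j(z),$$
where $M$ is the Hardy--Littlewood operator on $V_j^\perp$. By Kolmogorov's inequality, $\int_I(1+MB_j)^b\lesssim1$. Hence $\int_I\prod_j(1+MB_j)^{b/3}\lesssim1$ by Lemma \ref{le:LW}. This settles the part of the supremum with $r\ge2^{-m-2}$.

\textbf{Step 2. Oscillation along a random walk.} Let $Z_m$ be uniformly distributed on $3I$ and independent of the $U_l$. Put $Z_{l+1}=Z_l+2^{-l}U_l$ for $l\ge m$. The limit $Z_\infty$ has density at most $1$, and $|Z_\infty-Z_l|_\infty\le2^{-l}$. Define
\begin{align*}
o_l&=\sum_j\sup_{|v|_\infty\le2^{-l}}2^{-l}|\nabla g_j^{l+1}(Z_l+v)|,\\
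d_l&=\sum_j\sup_{|v|_\infty\le2^{-l}}2^{-l}|P_{V_j}\nabla g_j^{l+1}(Z_l+v)|.
\end{align*}
We claim that, for every $\delta>0$,
\begin{equation}\label{eq:osc}
\PP\Big(\sum_{l\ge m}o_l^2>R^2\Big)\lesssim\frac1R,\qquad\PP\Big(\sum_{l\ge m}d_l^2>\delta^2\Big)\lesssim\frac{\kappa^{1/4}}\delta.
\end{equation}
The first bound follows from Lemma \ref{le:square}, because
$$\Big(\sum_{l\ge m}o_l^2\Big)^{1/2}\lesssim\sum_{i,j}S_{\partial_i\Phi}\,g_j(Z_\infty).$$
For the second, let $\zeta^{(i)}$ be one of the coordinates of $V_j$. Put $\chi_i(\zeta)=\chi(\zeta^{(i)}/(3\sqrt\kappa))$ and define $K$ by
$$\wh K=\wh{\partial_i\Phi}\,\chi_i+\wh{\partial_i\Phi}\,(1-\chi_i)\big(1-\chi(\sqrt\kappa|\zeta|)\big).$$
We have $\wh K=\wh{\partial_i\Phi}$ on $\{|\zeta^{(i)}|\le\sqrt\kappa+\kappa|\zeta|\}$. Therefore
$$(\partial_i\Phi)_l*g_j=K_l*\widetilde g_j+(\partial_i\Phi)_l*(g_j-\widetilde g_j),\qquad l\ge m.$$
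The first part of $K$ is the convolution of $\Phi$, in the $i$th variable, with the derivative of an $L^1$-normalized bump of width $\kappa^{-1/2}$. Its norm $\norm{\cdot}_*$ is $\lesssim\kappa^{1/2}\kappa^{-1/4}$. Every Schwartz seminorm of the second part is $O(\kappa)$, since $\wh\Phi$ is a Schwartz function and only $|\zeta|\ge\kappa^{-1/2}$ contributes. Thus $\int K=0$ and $\norm{K}_*\lesssim\kappa^{1/4}$. Lemma \ref{le:square} completes the proof of \eqref{eq:osc}.

\textbf{Step 3. An approximate supermartingale.} Put
$$\Psi_l=\Psi(g_1^l(Z_l),\dots,g_4^l(Z_l)).$$
By \eqref{eq:top} and Lemma \ref{le:LW}, $\E\Psi_m\lesssim1$. We claim that, when $\Psi_l\le R$ and $o_l\le R$,
\begin{equation}\label{eq:super}
\E(\Psi_{l+1}\mid Z_m,\dots,Z_l)\le\Psi_l+C(R)\,o_ld_l.
\end{equation}
Fix $Z_l$ and regard $s_j=g_j^{l+1}(Z_l+2^{-l}U_l)$ as a function of $U_l\in I$. By \eqref{eq:mart}, its mean is $\bar s_j=g_j^l(Z_l)\le R^3$. Let $s_j'$ be the average of $s_j$ over the variables of $V_j$. Then $|s-s'|\lesssim d_l$, and both $s$ and $s'$ lie within $O(o_l)$ of $\bar s$. The second derivatives of $\Psi$ are bounded on bounded subsets of $[0,\infty)^4$, so
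$$\Psi(s)\le\Psi(s')+\nabla\Psi(\bar s)\cdot(s-s')+C(R)\,o_ld_l.$$
The middle term has mean zero. By Lemma \ref{le:LW}, the mean of $\Psi(s')$ is at most $\Psi(\bar s)$. This proves \eqref{eq:super}.

Let $0<\sigma\le R$. Stop the walk at the first $l$ for which
$$\Psi_l>\sigma,\quad\text{or}\quad\sum_{i=m}^lo_i^2>R^2,\quad\text{or}\quad\sum_{i=m}^ld_i^2>\delta^2.$$
Before this time, the errors in \eqref{eq:super} add up to at most $C(R)R\delta$. Optional stopping and \eqref{eq:osc} give
$$\PP\big(\sup_l\Psi_l>\sigma\big)\lesssim\frac{1+C(R)R\delta}\sigma+\frac1R+\frac{\kappa^{1/4}}\delta.$$
We choose first $\delta$ and then $\kappa$ small in terms of $R$, and obtain
\begin{equation}\label{eq:weak}
\PP\big(\sup_l\Psi_l>\sigma\big)\lesssim\sigma^{-1},\qquad0<\sigma\le R.
\end{equation}

\textbf{Step 4. Small scales.} Let $S$ be the set of $z\in I$ at which the expression defining $\mathcal M(z)$ exceeds $\sigma$ for some $r\le2^{-m-2}$. For $z\in S$, let $l\ge m$ be the least integer for which such an $r$ lies in $(2^{-l-3},2^{-l-2}]$. If $Z_\infty=z$ and $|Z_\infty-Z_l|_\infty\le2^{-l-2}$, then $z+[-r,r]^n\subset Z_l+2^{-l}I$, and so $\Psi_l\gtrsim\sigma$.

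On the event $Z_\infty\in I$, the joint law of $Z_\infty$ and $(U_i)_{i\ge m}$ is the product of $3^{-n}dz$ and the law of $(U_i)_{i\ge m}$. Also $\PP(|Z_\infty-Z_l|_\infty\le2^{-l-2})\gtrsim1$. Consequently, for a small constant $c>0$,
$$|S|\lesssim\PP\big(\sup_l\Psi_l>c\sigma\big).$$
By \eqref{eq:weak}, $|S|\lesssim\min(1,\sigma^{-1})\le\sigma^{-b}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:cone}}
By taking Fej\'er means and using Fatou's lemma, we may assume that all the functions are trigonometric polynomials and that no $F_j$ vanishes identically. Fix $x\in X$ and regard them as functions of $z\in\R^n$ through $F(x+z)$.

Fix $b\in(3a,1)$ and $N$ with $(N-n)(b-3a)>6n$. For a dyadic cube $Q$ with centre $c_Q$ and side $\ell_Q$, put
$$[F]_Q=\int_{\R^n}|F(c_Q+\ell_Qz)|(1+|z|)^{-N}dz.$$
Suppose that $Q''$ lies $i$ generations above $Q'$. Splitting the integral at $3Q''$, we get
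\begin{equation}\label{eq:tails}
[F]_{Q'}\lesssim2^{in}\langle|F|\rangle_{3Q''}+2^{-i(N-n)}[F]_{Q''}\lesssim2^{in}[F]_{Q''}.
\end{equation}
Let $i$ be a large integer, to be fixed in Step 2, and put $L=2^{i(N-n)}$.

\textbf{Step 1. Stopping cubes.} Start from a large dyadic cube $Q^0$, with $N_j(Q^0)=[F_j]_{Q^0}$. Suppose that $Q$ and the numbers $N_j(Q)\ge[F_j]_Q$ have been constructed. The successors of $Q$ are the maximal dyadic cubes $Q'\subset Q$ such that $[F_j]_{Q'}>LN_j(Q)$ for some $j$. For these cubes we set
$$N_j(Q')=\max\big(N_j(Q),[F_j]_{Q'}\big),\qquad\vartheta(Q')=\prod_j\Big(\frac{N_j(Q')}{N_j(Q)}\Big)^{1/3}.$$
Comparing $Q'$ with its parent, we find that
\begin{equation}\label{eq:range}
L^{1/3}<\vartheta(Q')\le R:=CL^{4/3}.
\end{equation}

Fix a Schwartz function $\varphi$ with $0<\varphi(z)\le(1+|z|)^{-N}$ whose Fourier transform is supported in $\{|\zeta|\le\frac12\}$. Translate and dilate so that $Q=I$, and put $g_j=\varphi F_j/N_j(Q)$. Then $\norm{g_j}_1\le1$.

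If $i$ is large, \eqref{eq:tails} shows that every successor $Q'$ lies at least $i$ generations below $Q$. By maximality, the cube $Q''$ lying $i$ generations above $Q'$ satisfies $[F_j]_{Q''}\le LN_j(Q)$ for all $j$. Using \eqref{eq:tails} again, we obtain
\begin{equation}\label{eq:ratio}
N_j(Q')/N_j(Q)\lesssim2^{in}\big(1+\langle g_j\rangle_{3Q''}\big).
\end{equation}
In particular, on each successor the maximal function of some $g_j$ is $\gtrsim2^{-in}L$. For large $i$, the weak type $(1,1)$ inequality gives
\begin{equation}\label{eq:sparse}
\sum_{Q'}|Q'|\le\tfrac12|Q|.
\end{equation}

\textbf{Step 2. Contraction.} Let $\kappa$ be given by Lemma \ref{le:local} for the number $R$ in \eqref{eq:range}. Call $Q$ \emph{regular} if $[G]_Q\le\kappa^nN_4(Q)$. For regular $Q$, Lemma \ref{le:local} applies with $\widetilde g_j=g_j$ for $j\le3$ and $\widetilde g_4=\varphi H/N_4(Q)$. By \eqref{eq:ratio}, $\vartheta(Q')\lesssim2^{2in}\mathcal M$ on $Q'$. Hence, for all $\sigma>0$,
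$$\sum_{\vartheta(Q')>\sigma}|Q'|\lesssim2^{2in}\sigma^{-b}|Q|.$$
Together with the lower bound in \eqref{eq:range}, this gives
$$\sum_{Q'}|Q'|\vartheta(Q')^{3a}\lesssim2^{2in}L^{-(b-3a)/3}|Q|.$$
The implied constant does not depend on $i$. By the choice of $N$, we can fix $i$ so large that the sum is at most $\frac12|Q|$. This also fixes $L$, $R$ and $\kappa$ in terms of $n$ and $a$. Writing $\mathcal N(Q)=\prod_jN_j(Q)^a$, we have shown that
$$\sum_{Q'}|Q'|\mathcal N(Q')\le\tfrac12|Q|\mathcal N(Q)\qquad\text{if $Q$ is regular}.$$
If $Q$ is not regular, the same inequality holds with $R^{3a}$ in place of $\frac12$.

\textbf{Step 3. Summation.} Let $\Sigma$ be the sum of $|Q|\mathcal N(Q)$ over all stopping cubes. It is finite, by \eqref{eq:sparse} and the boundedness of the $F_j$. On the part of $Q$ not covered by its successors, $F_j\lesssim N_j(Q)$. Therefore
$$\int_{Q^0}\prod_jF_j^a\lesssim\Sigma,\qquad\Sigma\le|Q^0|\mathcal N(Q^0)+\tfrac12\Sigma+R^{3a}\sum_{Q\text{ not regular}}|Q|\mathcal N(Q).$$
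We always have $N_j(Q)\lesssim\inf_QMF_j$. If $Q$ is not regular, then also $N_4(Q)\lesssim\inf_QMG$. The uncovered parts of the stopping cubes are disjoint and have measure at least $|Q|/2$. Thus
$$\Big\langle\prod_jF_j^a\Big\rangle_{Q^0}\lesssim\mathcal N(Q^0)+\big\langle(MF_1\,MF_2\,MF_3\,MG)^a\big\rangle_{Q^0}.$$
Integrate in $x\in X$ and let the side of $Q^0$ tend to infinity. Then $[F_j]_{Q^0}$ tends uniformly to a constant multiple of $\int_XF_j=F_j^{**}(1)$. Moreover, $\int_XF_4=\int_XG\le G^{**}(1)$. Since the functions $F_j^{**}$ and $G^{**}$ are non-increasing, the first term obeys the required bound. So does the second, by the Hardy--Littlewood rearrangement inequality and Lemma \ref{le:transfer}(i). \qed

\section{Proof of Theorem \ref{th:main}}\label{sec:main}
\subsection{The classes of weights}
Let $n=d+1$. We first fix parameters that depend only on $d$. Define $q$ by $q'=4d+\frac12$, so that $\frac p2<q<2$, and put $s=2q'$. Since $2d/q'<\frac12$, there are exponents $1<r_0<\dots<r_d<2$ with $\frac1{r_k}-\frac1{r_{k+1}}>\frac2{q'}$. Hence we can choose $a<\frac13$ such that
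\begin{equation}\label{eq:exponents}
a\Big(\frac1{r_k}+\frac2q+1-\frac1{r_{k+1}}\Big)>1,\qquad0\le k<d.
\end{equation}
With $\kappa=\kappa(n,a)$ from Theorem \ref{th:cone}, set
$$\kappa_d=\tfrac12,\qquad\kappa_k=\kappa^2\kappa_{k+1}/30,\qquad J=40d/\kappa_0.$$

Let $\Xi\subset\R^d$ be a finite set with at least two points. Let $\Lambda$ be the group generated by the vectors $(\xi,|\xi|^2)$, $\xi\in\Xi$, and let $X$ be its dual. Throughout this section,
$$f=\sum_{\xi\in\Xi}c_\xi e_{(\xi,|\xi|^2)},\qquad\sum_{\xi\in\Xi}|c_\xi|^2=1.$$
Define the finite constant
$$\Theta=\Theta(\Xi)=\sup_f\sup_{0<t\le1}t^{1/q}(|f|^2)^{**}(t).$$
Since $\norm{f}_p^p\le\Theta^{p/2}\int_0^1t^{-p/(2q)}dt$, it suffices to bound $\Theta$ independently of $\Xi$.

For $0<\alpha\le1$ we always write $\lambda=\Theta\alpha^{-1/q}$. For $A\subset\R^d$, let $f_A$ be the part of $f$ with $\xi\in A$. Put $\mu(A)=\norm{f_A}_2^2$ and, if $\mu(A)>0$, put $F_A=|f_A|^2/\mu(A)$. The definition of $\Theta$ gives
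\begin{equation}\label{eq:apriori}
F_A^{**}(t)\le\lambda(\alpha/t)^{1/q}.
\end{equation}
The frequencies of $|f_A|^2$ have the form
\begin{equation}\label{eq:chord}
(\eta,\tau)=\big(\xi'-\xi,\ (\xi'-\xi)\cdot(\xi'+\xi)\big),\qquad\xi,\xi'\in A.
\end{equation}

For a subspace $E\subset\R^d$ of dimension $k$, define
\begin{gather*}
\Gamma(E)=\{(\eta,\tau):|P_E\eta|\le\kappa_k|\eta|\},\\
\mathcal W(E,\alpha)=\Big\{W:\ 0\le W\le1,\ \int_XW^{r_k}\le\alpha,\ \spec W\subset\Gamma(E)\Big\}.
\end{gather*}
This class is closed under averaging of translates. Its elements satisfy $\norm{W}_r\le\alpha^{1/r}$ for every $r\ge r_k$. In particular,
\begin{equation}\label{eq:mean}
\int_XW\le\alpha^{1/q'}=\lambda\alpha/\Theta.
\end{equation}
Finally, put
$$\varepsilon_k=\sup\frac1{\lambda\alpha}\int_XW|f|^2,$$
where the supremum is over all $f$, all $\alpha$, all $E$ of dimension $k$ and all $W\in\mathcal W(E,\alpha)$. By Lemma \ref{le:pairing}, $0<\varepsilon_k\lesssim1$.

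For $k=0$, the indicator of any set of measure $\alpha$ belongs to the class. For $k=d$ we have $\Gamma(E)=\{\eta=0\}$, so $\int W|f|^2=\int W$ by \eqref{eq:chord}. Therefore
\begin{equation}\label{eq:ends}
\varepsilon_0\ge1,\qquad\varepsilon_d\le1/\Theta.
\end{equation}
We will show that $\varepsilon_k$ is small whenever $\varepsilon_{k+1}$ and $1/\Theta$ are small.

\subsection{Two separated cubes}
\begin{lemma}\label{le:pair}
Let $\dim E=k<d$. Let $A,B\subset\R^d$ be cubes of side $\ell$ with $\dist(A,B)\ge J\ell$ and $\mu(A),\mu(B)>0$. Assume that some $\xi_A\in A$ and $\xi_B\in B$ satisfy $|P_E(\xi_B-\xi_A)|\le\kappa_k|\xi_B-\xi_A|$. Then, for some $\theta=\theta(d)>0$ and every $W\in\mathcal W(E,\alpha)$,
$$\int_XWF_B\min(1,F_A/\lambda)\lesssim\varepsilon_{k+1}^\theta\lambda\alpha.$$
\end{lemma}
\begin{proof}
Put $h=|\xi_B-\xi_A|$, $v=(\xi_B-\xi_A)/h$ and $E'=E+\R v$. Since $|P_Ev|\le\frac12$, we have $\dim E'=k+1$. Write $\varepsilon=\varepsilon_{k+1}$ and $r=r_{k+1}$.

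\textbf{Step 1. A majorant of $F_B$.} The set
$$\mathcal K=\Big\{V:0\le V\le1,\ \int_XV^r\le\alpha\Big\}$$
is convex and weakly compact in $L^2(X)$. Let $\mathcal H$ be the space of real trigonometric polynomials with spectrum outside $\Gamma(E')$. The elements of $\mathcal K$ orthogonal to $\mathcal H$ form the class $\mathcal W(E',\alpha)$. By the minimax theorem \cite{Sion},
$$\inf_{H\in\mathcal H}\sup_{V\in\mathcal K}\int V(F_B-H)=\sup_{V\in\mathcal W(E',\alpha)}\int VF_B\le\varepsilon\lambda\alpha.$$
Choose $H\in\mathcal H$ for which the supremum on the left is at most $2\varepsilon\lambda\alpha$, and put $G=(F_B-H)_+$. Then $G+H\ge F_B\ge0$ and $\int H=0$. For a set $S$ of measure $t$, test with $V=\min(1,(\alpha/t)^{1/r})\one_{S\cap\{G>0\}}$. This gives
\begin{equation}\label{eq:G}
G^{**}(t)\le2\varepsilon\lambda\max\big(\alpha/t,\ (\alpha/t)^{1-1/r}\big).
\end{equation}

\textbf{Step 2. A change of variables.} Let $\beta=\kappa\kappa_{k+1}/5$. Define the linear map $(\eta,\tau)\mapsto\zeta=(\zeta_1,\dots,\zeta_4)$ by
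$$\zeta_1=P_E\eta,\quad\zeta_2=\frac{\tau-2\eta\cdot\xi_A}{2h},\quad\zeta_3=\frac{\tau-2\eta\cdot\xi_B}{2h},\quad\zeta_4=\beta P_{(E')^\perp}\eta.$$
Since $\eta\cdot v=\zeta_2-\zeta_3$ and $|P_Ev|\le\frac12$, we have
$$|P_{E'}\eta|\le2|P_E\eta|+2|\eta\cdot v|\le5|\zeta|,\qquad|\eta|\le6|\zeta|/\beta.$$
Thus the map is an isomorphism onto $E\oplus\R\oplus\R\oplus(E')^\perp\cong\R^n$, and $\kappa_k|\eta|\le\kappa|\zeta|$. We now check the four spectral conditions.
\begin{itemize}
\item On $\spec W$ we have $|\zeta_1|\le\kappa_k|\eta|\le\kappa|\zeta|$.
\item On $\spec F_A$, \eqref{eq:chord} gives $|\zeta_2|\le\sqrt d\,|\eta|/J\le\kappa_k|\eta|\le\kappa|\zeta|$.
\item In the same way, $|\zeta_3|\le\kappa|\zeta|$ on $\spec F_B$.
\item On $\spec H$ we have $|\zeta_4|\le\beta|\eta|\le\beta|P_{E'}\eta|/\kappa_{k+1}\le\kappa|\zeta|$.
\end{itemize}

\textbf{Step 3. Conclusion.} The image of $\Lambda$ under this isomorphism has the same dual group $X$. We may therefore apply Theorem \ref{th:cone} to $W$, $F_A$, $F_B$ and $G+H$. Using \eqref{eq:apriori}, \eqref{eq:G} and $W^{**}(t)\le\min(1,(\alpha/t)^{1/r_k})$, we get
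$$\int_X\Big(\frac{WF_AF_B^2}{\lambda^3}\Big)^a\lesssim\varepsilon^a\alpha\Big(\int_0^1t^{-a(\frac2q+1)}dt+\int_1^\infty t^{-a(\frac1{r_k}+\frac2q+1-\frac1r)}dt\Big).$$
The first integral converges because $a<\frac13$, and the second by \eqref{eq:exponents}.

Let $Y=W(F_B/\lambda)\min(1,F_A/\lambda)$. Then $Y^2\le WF_AF_B^2/\lambda^3$, so $\int Y^{2a}\lesssim\varepsilon^a\alpha$. Also $|\{Y>\sigma\}|\le\alpha\sigma^{-q}$ by \eqref{eq:apriori}. Splitting at the height $\sigma$, we obtain
$$\int_XY\lesssim(\sigma^{1-2a}\varepsilon^a+\sigma^{1-q})\alpha.$$
The choice $\sigma^{q-2a}=\varepsilon^{-a}$ proves the lemma with $\theta=a(q-1)/(q-2a)$.
\end{proof}

\subsection{A decomposition of the frequency set}
There are too many pairs of separated cubes to apply Lemma \ref{le:pair} to all of them. The next lemma selects a family of pairs of bounded total weight. The remaining pairs will be handled by orthogonality.

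Fix orthonormal coordinates in $\R^d$ and a translate of the dyadic grid. Let $v_0=d^{-1/2}(1,\dots,1)$ and
$$\mathcal C=\Big\{\eta\ne0:\ \Big|\frac\eta{|\eta|}-v_0\Big|\le\frac1{10\sqrt d}\Big\}.$$
An ordered pair $(A,B)$ of dyadic cubes of the same side $\ell$ is a \emph{Whitney pair} if $\dist(A,B)\ge J\ell$ and the distance between their parents is less than $2J\ell$. The products $A\times B$ partition $\{(\xi,\xi'):\xi\ne\xi'\}$, and each cube belongs to $O(1)$ Whitney pairs.

We call a Whitney pair a \emph{$\mathcal C$-pair} if $\mu(A),\mu(B)>0$ and $B-A$ meets $\mathcal C$. There are finitely many $\mathcal C$-pairs. Since $J\ge40d$, for a $\mathcal C$-pair and every $\eta\in\overline B-\overline A$ we have
\begin{equation}\label{eq:angles}
J\ell\le|\eta|\le3J\ell,\qquad\Big|\frac\eta{|\eta|}-v_0\Big|\le\frac1{5\sqrt d}.
\end{equation}

\begin{lemma}\label{le:cells}
For every $T\ge1$ there is a family $\mathcal Q$ of disjoint dyadic cubes with the following properties.
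\begin{enumerate}[label=(\roman*)]
\item For every affine hyperplane $\Pi$ with a normal vector in $\mathcal C$,
$$\sum_{Q\in\mathcal Q,\ \overline Q\cap\Pi\ne\emptyset}\mu(Q)\lesssim\frac1T.$$
\item The family $\mathcal P$ of $\mathcal C$-pairs $(A,B)$ such that $A\cup B$ lies in no cube of $\mathcal Q$ satisfies
$$\sum_{(A,B)\in\mathcal P}\min(\mu(A),\mu(B))\lesssim T.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Call $B$ a partner of $A$ if $(A,B)$ or $(B,A)$ is a $\mathcal C$-pair. For dyadic cubes of positive $\mu$-measure, put
$$\nu(A)=\sum_{B\text{ partner of }A}\min(\mu(A),\mu(B)),\qquad S(Q)=\sum_{A\supseteq Q}\frac{\nu(A)}{\mu(A)}.$$
Let $\mathcal Q$ consist of the maximal cubes with $S(Q)>T$.

(i) Suppose that $A$ has side $\ell$ and that $\overline A$ meets $\Pi$. By \eqref{eq:angles}, every point of a partner of $A$ is at a distance between $J\ell/2$ and $3J\ell$ from $\Pi$. Hence a given point lies in partners of only $O(1)$ such cubes $A$, counting all scales together. It follows that
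$$T\sum_{Q\in\mathcal Q,\ \overline Q\cap\Pi\ne\emptyset}\mu(Q)\le\sum_{Q\in\mathcal Q,\ \overline Q\cap\Pi\ne\emptyset}\mu(Q)S(Q)\le\sum_{\overline A\cap\Pi\ne\emptyset}\nu(A)\lesssim1.$$

(ii) A cube $A$ that lies in no cube of $\mathcal Q$ has $S(A)\le T$. The pairs with such a member contribute at most
$$\sum_{S(A)\le T}\nu(A)=\sum_\xi|c_\xi|^2\sum_{A\ni\xi,\ S(A)\le T}\frac{\nu(A)}{\mu(A)}\le T.$$
For the other pairs, $A\subset Q$ and $B\subset Q'$ with distinct $Q,Q'\in\mathcal Q$. We charge each of these pairs to one of its two members, in such a way that every point lies in $O(1)$ charged cubes. Their contribution is then $O(1)$.

Let $\ell$ be the side of $A$ and $B$. If $Q$ has side at most $8J\ell$, charge $A$. Otherwise, if $Q'$ has side at most $8J\ell$, charge $B$. For a given point, this allows only $O(1)$ values of $\ell$.

Suppose that both sides exceed $8J\ell$. The projections of $Q$ and $Q'$ onto some coordinate axis are disjoint dyadic intervals. Their distance is at most $3J\ell$ and is a multiple of the smaller length, so they are adjacent. Thus $A$ and $B$ are separated by a coordinate hyperplane that contains a face of $Q$ and a face of $Q'$. By \eqref{eq:angles}, every coordinate of a vector in $B-A$ is at least $J\ell/(2\sqrt d)$. Hence all points of one of the cubes $A$, $B$ are at a distance between $J\ell/(8\sqrt d)$ and $3J\ell$ from this hyperplane. Charge that cube. A given point lies in at most one cube of $\mathcal Q$, and each of its $2d$ faces allows $O(1)$ values of $\ell$.
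\end{proof}

\subsection{The induction}
\begin{proposition}\label{pr:step}
For $0\le k<d$, $T\ge1$ and $0<\delta\le1$,
$$\varepsilon_k\lesssim\Theta^{-1}+T^{-\frac1{2s}}+T\delta^{\frac{2-r_k}{2s}}+\big(T\delta^{-1}\varepsilon_{k+1}^\theta\big)^{\frac12}.$$
\end{proposition}
\begin{proof}
Let $W\in\mathcal W(E,\alpha)$, where $\dim E=k$. By taking Fej\'er means, we may assume that $W$ is a trigonometric polynomial. Take a finite smooth partition of unity on $\R^d\setminus\{0\}$, homogeneous of degree $0$, such that each of its members $m$ vanishes outside a rotated or reflected copy of $\mathcal C$. Set $m(0)=0$. By \eqref{eq:chord},
$$|f|^2=1+\sum_mm(D)|f|^2.$$
The constant term is estimated by \eqref{eq:mean}. We fix one $m$ and choose coordinates in which it vanishes outside $\mathcal C$.

Apply Lemma \ref{le:cells} to a translate of the dyadic grid. Two distinct points lie in the same $Q\in\mathcal Q$ exactly when both cubes of their Whitney pair lie in $Q$. Therefore
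\begin{equation}\label{eq:split}
m(D)|f|^2=\sum_{Q\in\mathcal Q}m(D)|f_Q|^2+\sum_{(A,B)\in\mathcal P}m(D)\big(f_B\overline{f_A}\big).
\end{equation}
We estimate the integral of each sum against $W$.

\textbf{Step 1. The cubes of $\mathcal Q$.} For $\zeta=(\eta,\tau)$ let
$$\Pi_\zeta=\{\xi\in\R^d:2\eta\cdot\xi=\tau\},\qquad Z_Q=\{\zeta:\Pi_\zeta\cap\overline Q\ne\emptyset\}.$$
For the frequency \eqref{eq:chord}, $\Pi_\zeta$ contains the midpoint of $\xi$ and $\xi'$. Hence $\spec|f_Q|^2\subset Z_Q=-Z_Q$.

The complement of $Z_Q$ is the disjoint union of two cones: $2\eta\cdot\xi-\tau$ is positive at all vertices $\xi$ of $Q$, or it is negative at all of them. Each cone is an intersection of $2^d$ open half-spaces. By Lemma \ref{le:transfer}(ii) and (iii), the function $V_Q=\one_{Z_Q}(D)m(-D)W$ satisfies $\norm{V_Q}_s\lesssim\alpha^{1/s}$.

Write $\norm{V_Q}_2=w_Q\alpha^{1/2}$, so that $w_Q\le1$. Plancherel's theorem and Lemma \ref{le:cells}(i) give $\sum_Q\mu(Q)w_Q^2\lesssim1/T$. By Lemma \ref{le:pairing}, \eqref{eq:apriori} and H\"older's inequality,
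\begin{align*}
\Big|\sum_Q\int W\,m(D)|f_Q|^2\Big|&=\Big|\sum_Q\mu(Q)\int V_QF_Q\Big|\\
&\lesssim\lambda\alpha\sum_Q\mu(Q)w_Q^{1/s}\lesssim T^{-\frac1{2s}}\lambda\alpha.
\end{align*}

\textbf{Step 2. The pairs of $\mathcal P$.} A pair that does not satisfy the hypothesis of Lemma \ref{le:pair} contributes nothing, because $\spec W\subset\Gamma(E)$. We discard such pairs.

For a pair of side $\ell$, put
$$\mathcal Y_\ell=\Big[\frac1{J\ell},\frac2{J\ell}\Big),\qquad\omega_\ell(z)=\ell^d(1+\ell|z|)^{-d-1}\quad(z\in\R^d).$$
The frequencies of $f_B\overline{f_A}$ satisfy $J\ell\le|\eta|\le3J\ell$. For $y\in\mathcal Y_\ell$, the symbol $m(\eta)e^{2\pi y|\eta|}/(2\pi y|\eta|)$, cut off smoothly to a neighbourhood of this annulus, has a kernel bounded by $C\omega_\ell$. Consequently,
\begin{equation}\label{eq:onepair}
\Big|\int W\,m(D)(f_B\overline{f_A})\Big|\lesssim\int_{\mathcal Y_\ell}\int_X|W_y'|\ \omega_\ell*(|f_A||f_B|)\,\frac{dy}y.
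\end{equation}
The right-hand side and the hypothesis of Lemma \ref{le:pair} are symmetric in $A$ and $B$. We rename the two cubes, if necessary, so that $\mu(B)\le\mu(A)$.

The left-hand side of \eqref{eq:split} does not depend on the grid. We may therefore average over the translation of the grid, chosen uniformly in $[0,2^N)^d$, where $2^N$ exceeds the diameter of $\Xi$. Denote this average by $\E$, and abbreviate
$$\mathbf S[\,\cdots]=\E\sum_{(A,B)}\int_{\mathcal Y_\ell}(\cdots)\,\frac{dy}y,$$
where the sum is over the pairs that have been retained. It remains to estimate
$$\mathcal I=\int_X\mathbf S\Big[\sqrt{\mu(A)\mu(B)}\,|W_y'|\ \omega_\ell*\sqrt{F_AF_B}\Big].$$

We record three facts. First, Lemma \ref{le:cells}(ii) and \eqref{eq:apriori} give
\begin{equation}\label{eq:light}
\mathbf S[\mu(B)]\lesssim T,\qquad F^\flat:=\mathbf S[\mu(B)\,\omega_\ell*F_B],\qquad(F^\flat)^{**}(t)\lesssim T\lambda(\alpha/t)^{1/q}.
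\end{equation}
Second, for $\ell\le2^N$, two points $\xi,\xi'$ lie in the same cube of side $\ell$ with probability $\prod_i(1-|\xi_i-\xi_i'|/\ell)_+$. Hence $\E\sum_{A\text{ of side }\ell}|f_A|^2$ is the convolution of $|f|^2$ with a product of $d$ one-dimensional Fej\'er kernels. By $d+1$ applications of Lemma \ref{le:transfer}(i), the function
\begin{equation}\label{eq:heavy}
F^\sharp:=\sup_{\ell\le2^N}\ \omega_\ell*\E\sum_{A\text{ of side }\ell}|f_A|^2\quad\text{satisfies}\quad(F^\sharp)^{**}(t)\lesssim\lambda(\alpha/t)^{1/q}.
\end{equation}
Third, the intervals $\mathcal Y_\ell$ are disjoint, and each cube belongs to $O(1)$ pairs.

Write $\mathcal I=\mathcal I_1+\mathcal I_2$, where $\mathcal I_1$ is the part with $W_y\le\delta$ and $\mathcal I_2$ is the part with $W_y>\delta$.

\textbf{Step 3. Small values of the weight.} Apply the Cauchy--Schwarz inequality to $\mathbf S$ and to the convolution, at each point of $X$. This gives
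$$\mathcal I_1\lesssim\int_Xg_\delta(W)\,(F^\sharp F^\flat)^{1/2}\le\int_Xg_\delta(W)\,(F^\sharp+F^\flat).$$
By Lemma \ref{le:small}, $\norm{g_\delta(W)}_2\lesssim\delta^{(2-r_k)/2}\alpha^{1/2}$. By Lemma \ref{le:transfer}(iv), $\norm{g_\delta(W)}_s\lesssim\alpha^{1/s}$. Lemma \ref{le:pairing}, \eqref{eq:light} and \eqref{eq:heavy} now yield
$$\mathcal I_1\lesssim T\delta^{\frac{2-r_k}{2s}}\lambda\alpha.$$

\textbf{Step 4. Large values of the weight.} Put $R_{AB}=F_B\min(1,F_A/\lambda)$. Then $F_AF_B\le(\lambda+F_A)R_{AB}$. Since $\one_{\{W_y>\delta\}}\le W_y/\delta$, the Cauchy--Schwarz inequality gives
$$\mathcal I_2^2\le\int_X\mathbf S\big[\mu(A)|W_y'|^2\,\omega_\ell*(\lambda+F_A)\big]\cdot\frac1\delta\,\mathbf S\Big[\mu(B)\int_X(\omega_\ell*W_y)R_{AB}\Big].$$
The first factor is $\lesssim\int_Xg(W)^2(\lambda+F^\sharp)$. By Lemma \ref{le:transfer}(iv), $\|g(W)^2\|_r\lesssim\alpha^{1/r}$ for $r=1,2,s$. Hence this factor is $\lesssim\lambda\alpha$, by Lemma \ref{le:pairing} and \eqref{eq:heavy}.

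In the second factor, $\omega_\ell*W_y/\norm{\omega_\ell}_1$ is an average of translates of $W$, so it belongs to $\mathcal W(E,\alpha)$. By Lemma \ref{le:pair} and \eqref{eq:light}, this factor is $\lesssim T\delta^{-1}\varepsilon_{k+1}^\theta\lambda\alpha$. Thus
$$\mathcal I_2\lesssim\big(T\delta^{-1}\varepsilon_{k+1}^\theta\big)^{1/2}\lambda\alpha.$$
Adding the estimates and summing over $m$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that $\Theta(\Xi)\to\infty$ along a sequence of finite sets. By \eqref{eq:ends}, $\varepsilon_d\to0$. If $\varepsilon_{k+1}\to0$, then Proposition \ref{pr:step} gives
$$\limsup\varepsilon_k\lesssim T^{-\frac1{2s}}+T\delta^{\frac{2-r_k}{2s}}.$$
Letting first $\delta\to0$ and then $T\to\infty$, we find that $\varepsilon_k\to0$. After $d$ steps we get $\varepsilon_0\to0$, which contradicts \eqref{eq:ends}. Hence $\Theta$ is bounded in terms of $d$, and $\norm{f}_{L^p(X)}\lesssim1$. The limit in the statement of the theorem equals $\int_X|f|^p$.
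\end{proof}

\section{Applications}\label{sec:appl}
Throughout this section $p=2+\frac1{2d}$, so that $p'=2-\frac1{2d+1}$.

\subsection{Solution to Problem B}
\begin{corollary}\label{co:eigen}
Let $\phi$ be an eigenfunction of the Laplacian on a flat torus of dimension $d$, equipped with the normalized volume. Then
$$\norm{\phi}_p\lesssim\norm{\phi}_2\lesssim\norm{\phi}_1,$$
with constants depending only on $d$. Consequently, every weak limit of measures $|\phi_j|^2dx$, where the $\phi_j$ are $L^2$-normalized eigenfunctions, has a density in $L^{1+\frac1{4d}}$.
\end{corollary}
\begin{proof}
The spectrum $\Xi$ of $\phi$ is a finite subset of a sphere centred at the origin. The corresponding sum in Theorem \ref{th:main} has modulus $|\phi(x)|$, which gives the first inequality. The second follows from the first by H\"older's inequality. The last assertion follows from weak compactness in $L^{p/2}$.
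\end{proof}

The absolute continuity of these limits on $\T^d$ is due to Bourgain; see \cite{Jak}.

\subsection{Radial weights without monotonicity}
\begin{corollary}\label{co:radial}
For every $d\ge1$,
$$\sup_{r\ge0}\Big(\sum_{|n|=r}|\wh f(n)|^2\Big)^{\frac12}\lesssim\norm{f}_{L^{p'}(\T^d)}.$$
Hence every radial weight $u(n)=u_0(|n|)$ satisfies
$$\|u\wh f\,\|_{\ell^2}\lesssim\Big(\sum_{j=0}^\infty u_0(\sqrt j)^2\Big)^{\frac12}\norm{f}_{L^{p'}(\T^d)}.$$
\end{corollary}
\begin{proof}
Let $\phi$ be the part of the Fourier series of $f$ with $|n|=r$. By Corollary \ref{co:eigen},
$$\norm{\phi}_2^2=\int f\overline\phi\le\norm{f}_{p'}\norm{\phi}_p\lesssim\norm{f}_{p'}\norm{\phi}_2.$$
The weighted inequality follows by summing over the spheres.
\end{proof}

\begin{remark}
For $d\ge2$ these estimates lie outside the scope of \cite{ST}. Indeed, take a sphere with lattice points $n_1,\dots,n_N$, where $N$ is large. Define $Af(n_j)=\wh f(j,0,\dots,0)$, and $Af(n)=0$ for all other $n$. The operator $A$ is of joint strong type $(1,\infty;2,2)$ with constants $1$. For $f(x)=\sum_{j=1}^Ne(jx_1)$ we have $\norm{Af}_2=N^{1/2}$, while $\norm{f}_{p'}\lesssim N^{1/p}$.
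\end{remark}

\subsection{Observability from measurable sets}
We use the following theorem, proved by Miheev \cite{Mih} for the circle and by Hare \cite{Hare} in general. Let $\mathcal E$ be a $\Lambda(p)$ set, $p>2$, in the dual of a connected compact abelian group, and let $S$ be a subset of the group of positive measure. Then $\norm{f}_2\le C(\mathcal E,S)\norm{f}_{L^2(S)}$ for all $f\in L^2$ with spectrum in $\mathcal E$. Combining this with Theorem \ref{th:main}, we obtain our last result.

\begin{corollary}\label{co:obs}
Let $d\ge1$ and let $S\subset\T^{d+1}$ have positive measure. Then, for every $f\in L^2(\T^d)$,
$$\norm{f}_2^2\le C(S)\int_S\Big|\sum_{n\in\Z^d}\wh f(n)e(n\cdot x+|n|^2t)\Big|^2dx\,dt.$$
\end{corollary}

This is the case of zero potential in the conjecture studied in \cite{BZhu}. For cylinders $S=S_0\times(0,t_0)$ in dimension $d=2$, it was proved by Burq and Zworski \cite{BZw}.

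\end{document}
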